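\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\def\ZZ{\mathbb Z}\def\RR{\mathbb R}\def\CC{\mathbb C}\def\CP{\mathbb{CP}}
\def\db{\bar\partial}\def\Lie{\mathcal L}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Einstein Metrics on $\CP_2\#\CP_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The connected sum of $k$ complex projective planes, all with the same orientation, admits no Einstein metric when $k\geq 4$. By a recent theorem of Li and Sun \cite{ls}, it admits no toric one when $k\geq 2$. We show that the standard smooth manifold $\CP_2\#\CP_2$ nevertheless carries an Einstein metric, and in fact infinitely many. These metrics have negative Einstein constant.
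\end{abstract}

\section{Introduction}

A Riemannian metric $g$ is {\em Einstein} if $\Ric=\lambda g$ for some constant $\lambda$. A basic problem \cite{bes,survey} is to decide which smooth compact $4$-manifolds carry such metrics, and connected sums of projective planes are its simplest test cases. The Hitchin-Thorpe inequality $2\chi\geq 3|\tau|$, with Hitchin's analysis of equality \cite{hit}, rules out $k\CP_2$ for $k\geq4$. In the other direction, there has lately been rapid progress \cite{ls,oz}.

\begin{thm}[Li-Sun]
The manifold $k\CP_2\#l\overline{\CP}_2$ carries an Einstein metric with an effective isometric $2$-torus action if and only if $\chi\geq3|\tau|$.
\end{thm}

LeBrun and Li \cite{ll} paired these $\lambda>0$ metrics with $\lambda<0$ K\"ahler-Einstein metrics on homeomorphic complex surfaces, and so obtained Einstein metrics of both signs on infinitely many product manifolds. Neither of their building blocks is available on $\CP_2\#\CP_2$. This manifold has $\chi=4$ and $\tau=2$, so it violates the Li-Sun inequality and has no almost-complex structure in either orientation. Metrics of non-negative curvature are also excluded \cite{gl}.

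\begin{thm}[Gursky-LeBrun]
A compact oriented Einstein $4$-manifold with non-negative sectional curvature and non-zero positive-definite intersection form is homothetic to the Fubini-Study $\CP_2$.
\end{thm}

The other standard simply-connected $4$-manifolds with $b_2\le2$, namely $S^4$, $\CP_2$, $S^2\times S^2$ and $\CP_2\#\overline{\CP}_2$, have been known to be Einstein since Page's work \cite{page} in 1978. We settle the remaining case.

\begin{main}\label{A}
The connected sum $\CP_2\#\CP_2$, with its standard smooth structure, admits an Einstein metric.
\end{main}

The construction has an integer parameter, and therefore gives more.

\begin{main}\label{B}
There are infinitely many mutually non-homothetic Einstein metrics with $\lambda<0$ on $\CP_2\#\CP_2$.
\end{main}

We start from a K\"ahler-Einstein surface with three complex-hyperbolic cusps, built from the square of an elliptic curve. We close the cusps with non-K\"ahler Einstein pieces. This kills only three of the four generators of the fundamental group. To kill the fourth, we let the elliptic curve nearly degenerate, and twist the manifold along a torus which has become very small. There is one complex obstruction to gluing, and we remove it by varying the modulus of the curve.

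The closest precedent is Einstein Dehn filling of real-hyperbolic cusps, due to Anderson \cite{and} and Bamler \cite{bam}. Its literal complex-hyperbolic analogue, with disk bundles over tori, can fail \cite{dg}. Our fillings instead contain the Ooguri-Vafa metric \cite{ov}, which Gross and Wilson \cite{gw} used on $K3$ surfaces. Our configuration of curves is Hirzebruch's \cite{hir} with one curve omitted, and our twist is a Luttinger surgery \cite{lut}. Toric models for degenerating K\"ahler-Einstein metrics appear in \cite{zh}, and sharp asymptotics for a fixed cusp in \cite{fhj}. The chiral curvature condition that makes our fillings stable was studied in \cite{fks,art}.

\section{A Surgery Description of $\CP_2\#\CP_2$}\label{top}

Let $E=\CC/(\ZZ+\sigma\ZZ)$, and give $E\times E$ the coordinates $z=a+u\sigma$ and $z'=b+v\sigma$. Let $D_1=E\times0$, let $D_2=0\times E$, and let $D_3$ be the diagonal. Blowing up the origin turns these into disjoint elliptic curves of square $-1$. Let $U$ be their complement.

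We make two modifications. To {\em twist}, cut along $\{v=\frac12\}$ and reglue by $a\mapsto a+\phi(u)$, where $\phi:\RR/\ZZ\to\RR/\ZZ$ has degree one and vanishes outside a short interval avoiding $0$ and $\frac12$. This changes the Euler class of the torus fibration $(u,v)$ over a small disk, away from the $D_j$.

Next, let $\Phi$ be the $4$-manifold with a circle action which is free except for one isolated fixed point, and whose orbit space is a solid torus. Its boundary is a circle bundle of degree $\pm1$ over a torus. To {\em fill} the $j$-th end along a primitive class $x_j\in H_1(D_j)=\ZZ+\sigma\ZZ$, replace the normal disk bundle of the curve equivariantly by $\Phi$, so that $x_j$ bounds in the solid torus. Let $M$ be the result of twisting $U$ and filling all three ends.

\begin{prop}\label{diffeo}
If $x_1\in\sigma+\ZZ$, and $x_2,x_3$ form a basis of $\ZZ+\sigma\ZZ$, then $M$ is diffeomorphic to $\CP_2\#\CP_2$.
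\end{prop}

\begin{proof}
After changing $\sigma$ by an integer, we have $x_1=\sigma$. The disk bundle has orbit space (torus)$\times[0,1]$, with one boundary component fixed. Equivariant surgery on a loop $\gamma_j\subset D_j$ in the class $x_j$ attaches a $2$-handle to this orbit space, and compresses the fixed torus to a $(-1)$-sphere. Blowing down the sphere gives $\Phi$.

So let $Y$ be the twisted $E\times E$, surgered along such loops $\gamma_j$ avoiding the origin. It contains spheres $S_1,S_2,S_3$ of square $0$ through one point. We get $M$ by blowing up that point and blowing down the three proper transforms.

Take $\gamma_1=\{z'=0,\ a=\frac12\}$, with the product framing. The torus $\{v=0,\ a=\frac12\}$ meets $D_1$ in $\gamma_1$, misses $D_2$, and meets $D_3$ transversely in one point, which we let $\gamma_3$ avoid. Surgery on $\gamma_1$ compresses this torus to a sphere $G$ of square $0$. In the new $D^2\times S^2$, the spheres $S_1$ and $G$ use the disks over $\pm\partial_a$ and $\pm\partial_b$ respectively, so they are disjoint.

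A neighborhood of $S_1\cup S_2\cup S_3\cup G$ is thus given by the $0$-framed three-component Hopf link, together with a $0$-framed meridian $G$ of $S_3$. Surgery on $G$ and $S_1$ turns it into a $4$-ball, since $G$ cancels $S_3$ and then $S_1$ cancels $S_2$. Our blow-up and blow-downs instead give a Hopf link with framings $2$ and $1$, which is a punctured $\CP_2\#\CP_2$. Hence
$$M=\CP_2\#\CP_2\#\Sigma,$$
where $\Sigma$ is obtained from $Y$ by surgery on $S_1$ and $G$. We must show that $\Sigma=S^4$.

Let $\Sigma_0$ be the result of surgering only $\gamma_1$, $S_1$ and $G$. These surgeries occur in the slab $|v|\le\frac14$, and are equivariant under translation in $u$. From the orbit space of the slab they remove a neighborhood of a figure-eight spine of the middle torus, and they collapse the orbits over its boundary. The remaining $2$-cell of the middle torus lifts to a $3$-sphere, which splits the surgered slab as a connected sum of two copies of $S^1\times S^1\times D^2$. These copies are joined around the $v$-circle by $a\mapsto a+u$. Therefore
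$$\Sigma_0=(S^1\times S^3)\#(S^1\times S^3).$$

The projection $z'$ kills the $u$-orbits, and so induces a homomorphism $\pi_1(\Sigma_0)\to\pi_1(E-0)$. It is onto, as one sees on $D_2$. Both groups are free of rank two, so it is an isomorphism. It sends $\gamma_2,\gamma_3$ to simple closed curves whose classes form a homology basis. Non-separating simple curves on a punctured torus are determined up to isotopy by their homology classes, so $\gamma_2,\gamma_3$ are conjugate to the members of a free basis.

Every automorphism of $\pi_1(\Sigma_0)$ is induced by a diffeomorphism, and homotopic links are isotopic in dimension four. We may therefore take $\gamma_2,\gamma_3$ to be the two circles $S^1\times\{\mathrm{pt}\}$. Surgery on them gives $S^4$, whatever the framings.
\end{proof}

From now on $p$ is a large integer, $\zeta$ ranges over a small fixed closed disk centered at $2^{1/4}i$, and
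\begin{equation}\label{data}
\begin{gathered}
\sigma=p^5\zeta,\qquad T=\im\sigma\asymp p^5,\\
x_1=\sigma+p^6,\qquad x_2=p\sigma+1,\qquad x_3=(p+1)\sigma+1.
\end{gathered}
\end{equation}
Proposition \ref{diffeo} applies to these slopes. All choices below are made continuously in $\zeta$.

We normalize $\lambda=-6$ and fix a sufficiently small $\delta>0$. Constants $c,C>0$ are independent of $p$ and $\zeta$. We write $A\lesssim B$ for $A\le Cp^{C_0\delta}B$, where $C_0$ is absolute, while $C$ may depend on $\delta$ and on the number of derivatives involved. This absorbs powers of $\log p$. A quantity is {\em negligible} if it is $O(p^{-K})$ for all $K$, with all derivatives. Unmarked norms are $L^2$ norms, and local elliptic estimates are taken on local universal covers.

Suppose a region is fibered by tori or nilmanifolds of diameter at most $p^{-c}$. A tensor whose derivatives are all bounded by a fixed power of $p$ then differs negligibly from its fiberwise average, by repeated use of the Poincar\'e inequality. We call this the {\em averaging principle}.

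Finally, put $L=\nabla^*\nabla-2\mathring R$ on symmetric $2$-tensors. If $\sum\chi_i^2=1$, then
\begin{equation}\label{ims}
\langle Lh,h\rangle=\sum\langle L\chi_ih,\chi_ih\rangle-\sum\big\||d\chi_i|\,h\big\|^2 .
\end{equation}

\section{K\"ahler-Einstein Building Blocks}

Put $z_1=z'$, $z_2=-z$ and $z_3=z-z'$, so that $D_j=\{z_j=0\}$. Let $y_j=\im z_j$ and $P=\CC-\{0,1\}$. The surface $U$ is covered by open subsets of the following models.
\begin{enumerate}
\item[(a)] {\em The thick part.} Where all $|y_j|<T/3$, it is an open subset of $P\times P$, via $e^{2\pi iz_1}=\beta/\alpha$ and $e^{2\pi iz_2}=(1-\alpha)/(1-\beta)$. The exceptional curve is $\alpha=\beta$.
\item[(b)] {\em Three necks.} Where $|y_1|<\min(y_2,T-y_2)$, the coordinates $(z_1,z_2)$ embed it in the product of $P=(\CC/\ZZ)-0$ with the annulus $0<y_2<T$. The other necks are obtained by permuting indices.
\item[(c)] {\em Two triangles.} The regions $0<y_j<T$, with $\sum y_j=T$ or $2T$, are tube domains over triangles, modulo $\ZZ^2$.
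\item[(d)] {\em Three cusp regions.} Near $D_1$, use the coordinates $z_2$ and $\vartheta(z_2)/z_1$, where $\vartheta$ is the odd theta function with $\vartheta'(0)=1$. Put $y=y_2$ and $y'=\log|\vartheta(z_2)/z_1|$. The model is the tube over the region above the polygon with vertices $(kT,\pi k^2T)$, $k\in\ZZ$, modulo $\ZZ^2$ and $z_2\mapsto z_2+\sigma$. The {\em depth} is $\nu=y'-\pi y^2/T$.
\end{enumerate}
Each model has a complete K\"ahler-Einstein metric. In (a) and (b) it is a product of hyperbolic metrics. In (c) and (d) it is the translation-invariant metric of Cheng and Yau \cite{cy1,cy2}, which exists on the tube over any convex domain containing no line. These tube metrics are affinely natural, have uniformly bounded geometry, and are uniformly comparable to the Hilbert metrics of their bases. Dividing the coordinates by $T$ makes the bases independent of $p$.

In (c) and (d), let $s_1\le s_2$ be the Euclidean distances to the lines containing the two nearest edges, truncated at $T$; in (d) we take $|y|\le T$. In (a) and (b), let them be the corresponding logarithmic distances into the cusps of $P$ or into the annulus, truncated below at $1$. Outside $\{\nu\geq T\}$, every model is comparable to a product metric whose two circles have lengths $1/s_1$ and $1/s_2$. We use the models on the respective sets
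\begin{equation}\label{cover}
s_2\le T^{3/4},\qquad s_2/s_1\geq T^{1/4},\qquad s_1\geq T^{1/4}.
\end{equation}
Since $(T/s_2)(s_2/s_1)s_1=T$, these cover $U$ with overlaps of width $c\log T$.

\begin{prop}\label{ke}
For large $p$, the surface $U$ has a complete K\"ahler-Einstein metric $g_U$ which is $o(1)$-close, with all derivatives, to the models on the sets \eqref{cover}. On $\nu\geq Tp^\delta$ it differs negligibly from a complex-hyperbolic cusp. The cross-sections there are circle bundles over flat tori conformal to $E$, of volume $\asymp\nu^{-2}$ and diameter $O((T/\nu)^{1/2})$.
\end{prop}

\begin{proof}
On the overlaps, the coordinate changes are monomial in the thin directions, up to exponentially small terms. Two models are therefore uniformly equivalent on a ball of radius $c\log T$ about any point of their overlap. The logarithm $\phi$ of the ratio of their volume forms is bounded. The K\"ahler-Einstein equation gives $a^{i\bar j}\phi_{i\bar j}=\phi$, with $a^{i\bar j}$ uniformly elliptic. By the maximum principle and interpolation, $\phi$ and its derivatives are $O(T^{-c})$ at the center.

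Now patch the logarithms of the volume forms and apply $i\partial\db$. This gives a K\"ahler metric of bounded local geometry whose Ricci potential is $o(1)$ with all derivatives. The linearized Monge-Amp\`ere operator is the Laplacian plus a positive constant, so the implicit function theorem yields $g_U$.

As $\nu/T\to\infty$, the affinely normalized polygon converges to a parabola, whose tube is complex hyperbolic space, with volume density $\nu^{-3}$. Write the density of $g_U$ as $e^\phi\nu^{-3}$. By averaging, $\phi$ agrees to all orders in $T/\nu$ with a small bounded solution of the reduced ODE. The linearized ODE has solutions $\nu^3$ and $\nu^{-1}$. Its small bounded solutions therefore form a one-parameter family, and this is given by the densities $(\nu+\mathrm{const})^{-3}$, all complex hyperbolic.
\end{proof}

We recall Koiso's formulas \cite[12.92--12.93]{bes}. On Hermitian tensors, $L=\Delta_d+12$. Anti-Hermitian tensors correspond to symmetric elements $\mu\in\Lambda^{0,1}\otimes T^{1,0}$, and on these $L$ is a positive multiple of the $\db$-Laplacian. This Laplacian also preserves the skew elements, on which it is uniformly positive. On vector fields, $\db^*\db$ is a positive multiple of $\nabla^*\nabla+6$.

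\begin{prop}\label{gap}
There are anti-Hermitian tensors $\kappa,k_1,k_2,k_3$ on $U$, uniformly bounded with all derivatives, with the following properties.
\begin{enumerate}
\item[(i)] Each $k_j$ vanishes near the centers of the triangles and on $\nu\geq CT$. In every $H^m$, we have $k_j=O(T^{-1/2})$, while $\db k_j$, $\db^*k_j$ and $\kappa-\sum k_j$ are $O(T^{-1})$.
\item[(ii)] $\db\kappa=\db^*\kappa=0$. In all three cusps, the horizontal trace-free part of $\kappa$ is, up to negligible terms, the constant tensor $d\bar z\otimes\partial_z$ of $E$.
\item[(iii)] Every symmetric $2$-tensor $h\in H^1$ can be written $h=c_0\kappa+c_1k_1+c_2k_2+w$, with $c_i\in\CC$ and
$$T^{-2}(|c_1|^2+|c_2|^2)+\|w\|_{H^1}^2\le C\langle Lh,h\rangle .$$
\end{enumerate}
\end{prop}

\begin{proof}
{\em Construction.} Let $\psi$ be a bump function on $(\frac13,\frac23)$ with integral $1$. On the first neck, let $\mu_1$ be $\psi(y_2/T)\,d\bar z_2\otimes\partial_{z_2}$, cut off where $s_1\asymp T$. Define $\mu_2,\mu_3$ similarly. The supports of $\mu_j$ and $\db\mu_j$ have volumes $O(T^{-1})$ and $O(T^{-2})$.

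On a tube, invariant elements of $\Lambda^{0,1}\otimes T^{1,0}$ are $\CC^2$-valued $1$-forms on the base, and $\db$ becomes $d$, up to a constant. Near the boundary of each polygon, $\sum\mu_j$ is the differential of a map onto that boundary which is constant near the vertices. Extend this map over each triangle. In (d), interpolate it equivariantly to $(y,y')\mapsto(y,\pi y^2/T)$. We obtain a bounded $\db$-closed form $\mu_0$, which agrees with $\sum\mu_j$ off a set of volume $O(T^{-2})$.

For $0\le j\le3$, solve $\db^*\db X_j=\db^*\mu_j$. By the maximum principle, $X_j$ is bounded with all derivatives. Put $\kappa=\mu_0-\db X_0$; being harmonic, it is symmetric. For $j\geq1$, the skew part of $\mu_j-\db X_j$ is $O(T^{-1})$ in $H^m$. Discard it, and cut off as required in (i), to get $k_j$. This proves (i). For (ii), note that a Heisenberg-invariant $X_0$ has rotational weights $0,\pm1$, so $\db X_0$ has no component of weight $\pm2$.

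{\em Periods.} Average a form $\mu$ over the tori of one triangle. Integrate it along the $j$-th side of the inner triangle $\{s_1\geq s\}$, divide by $T$, and average over $s\in[C,C+1]$. Call the result $\Pi_j(\mu)\in\CC^2$. The volume density is $(s_1s_2)^{-2}$, so Cauchy-Schwarz and Stokes' theorem give
\begin{equation}\label{per}
|\Pi_j(\mu)|\le CT^{1/2}\|\mu\|,\qquad \Big|\sum_j\Pi_j(\mu)\Big|\le CT\|\db\mu\| .
\end{equation}
Since $X_j$ is bounded, $\Pi_i(k_j)=\delta_{ij}e_j+O(T^{-1/2})$, where the $e_j$ are the sides of the unit triangle. In particular, $k_{\mathbf c}:=\sum c_jk_j$ has norm $\asymp|\mathbf c|T^{-1/2}$.

{\em The spectral gap.} We claim that, on anti-Hermitian tensors, the spectral subspace of $L$ for some fixed interval $[0,c)$ has complex dimension at most $3$. By \eqref{ims}, it suffices to examine the models. On the sets \eqref{cover}, the circle in (b) and the tori in (c) and (d) have diameter $o(1)$, so only invariant tensors matter there.

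On a product of hyperbolic surfaces, $L$ is a sum of commuting non-negative operators on the factors. These act on functions, $1$-forms and quadratic differentials, and each has positive spectrum on a cusp. The operator on $1$-forms is always strictly positive. On $P$ there are no $L^2$ holomorphic quadratic differentials. On the annulus the invariant ones are multiples of $dz^2$, and the constants are not in $L^2$. So (a) has a gap, and each neck has a gap above a one-dimensional kernel.

At infinity, (c) and (d) approach products with a cusp factor, or a complex-hyperbolic cusp. The latter also has a gap, by \eqref{chiral} below. So we need only exclude an invariant $L^2$ harmonic form $\mu$. Rescale so that $T=1$. Elliptic estimates give $|\mu|\le C\mathsf v^{-1/2}$, where $\mathsf v$ is the volume of a unit ball. Here $\mathsf v\asymp(s_1s_2)^{-1}$ near the polygon, and $\mathsf v\asymp\nu^{-2}$ in the cusp.

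Write $\mu=dX$ on the convex base. In the affine coordinates $s_1,s_2$ at a vertex,
$$|\partial_iX^k|\le C(s_k/s_i)(s_1s_2)^{1/2}.$$
Thus $X$ extends continuously to the polygon and is constant on it. Take this constant to be zero, which also makes $X$ invariant under the deck transformation in (d). Integrating from the boundary, vertically in the cusp, gives $|X|\le C\mathsf v^{-1/2}$ in the metric norm. A ball of radius $R$ is covered by $O(R^2)$ unit balls, so the $L^2$ mass of $X$ grows polynomially. But $(\nabla^*\nabla+6)X=0$, which forces exponential growth unless $X=0$. This proves the claim.

{\em Conclusion.} By the claim and (i), the span of the $k_j$ projects isomorphically onto the low spectral subspace. Hence any anti-Hermitian $\mu$ equals $k_{\mathbf c}+w$, where $\mathbf c$ is linear in $\mu$ and
$$\|w\|_{H^1}\le C\big(\langle L\mu,\mu\rangle^{1/2}+|\mathbf c|/T\big).$$
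For $\mu=\kappa$ we have $\mathbf c=(1,1,1)+O(T^{-1/2})$. Subtracting a multiple of $\kappa$, we may therefore assume $c_3=0$. Then \eqref{per} gives
$$|c_1e_1+c_2e_2|\le CT\langle L\mu,\mu\rangle^{1/2}+CT^{-1/2}|\mathbf c|.$$
Since $e_1$ and $e_2$ are independent, (iii) follows.
\end{proof}

\section{Non-K\"ahler Fillings}

Let $R^-=W^-+s/12$ be the anti-self-dual block of the curvature operator. View a trace-free symmetric tensor $h$ as a self-dual $2$-form with values in $\Lambda^-$. For an Einstein metric, $\mathring R$ acts on such tensors as $W^++W^--s/12$, and $\Lambda^-$ has anti-self-dual curvature. The Weitzenb\"ock formula for self-dual forms therefore gives
\begin{equation}\label{chiral}
\langle Lh,h\rangle=2\|d^\nabla h\|^2-2\langle R^-h,h\rangle .
\end{equation}

\begin{prop}\label{ode}
There is an Einstein metric
$$g_*=dt^2+a^2dx^2+b^2\theta^2+c^2dz^2,\qquad d\theta=dx\wedge dz,\qquad t_*<t<\infty,$$
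with $R^-<0$ and the following asymptotics, which may be differentiated.
\begin{enumerate}
\item[(i)] As $t\to\infty$, it approaches a complex-hyperbolic cusp $g_\infty$, with $a,c\propto e^t$ and $b\propto e^{2t}$. In the unit coframe of $g_\infty$, for some $c_*>0$,
$$g_*=g_\infty-c_*e^{-4t}(e_x^2-e_z^2)+O(e^{-6t}).$$
\item[(ii)] As $t\to t_*$, there is a coordinate $r\to0$ in which $g_*$ agrees, with relative error $O(r)$, with
\begin{equation}\label{gh}
V(dr^2+r^2dx^2+dz^2)+V^{-1}\theta^2,\qquad V=\log(r_0/r).
\end{equation}
The eigenvalues of $-R^-$ tend to $0,3,3$, and the smallest is $r^{2+o(1)}$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $n=b/(2ac)$, $\mathsf X=a'/a+n$, $\mathsf Y=b'/b-n$, $\mathsf Z=c'/c+n$, and
$$\lambda_1=\mathsf{YZ},\qquad\lambda_2=\mathsf{XZ}-2n\mathsf Y,\qquad\lambda_3=\mathsf{XY}.$$
The connection forms of $\Lambda^-$ are, up to sign, $a\mathsf X\,dx$, $b\mathsf Y\theta$ and $c\mathsf Z\,dz$. The Einstein equations are therefore
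$$(a\mathsf X)'=a\lambda_1,\quad(b\mathsf Y)'=b\lambda_2,\quad(c\mathsf Z)'=c\lambda_3,\quad\lambda_1+\lambda_2+\lambda_3=6,$$
and the $\lambda_i$ are then the eigenvalues of $-R^-$. Set $q=2n\mathsf Y/(\mathsf{XZ})$ and $w=\lambda_2/(1-q)$, and let a dot denote $\mathsf{XYZ}\,d/dt$. The equations become
\begin{align*}
\dot\lambda_1&=\lambda_1\lambda_3(\lambda_3-\lambda_1)+w\lambda_1(\lambda_2-\lambda_1),\\
\dot\lambda_2&=w\lambda_1(\lambda_1-\lambda_2)+w\lambda_3(\lambda_3-\lambda_2),\\
\dot\lambda_3&=\lambda_1\lambda_3(\lambda_1-\lambda_3)+w\lambda_3(\lambda_2-\lambda_3),\\
\dot q&=q(w\lambda_2-\lambda_1^2-\lambda_3^2).
\end{align*}
Conversely, any orbit with $\lambda_i>0$ and $0<q<1$ determines an Einstein metric.

The fixed point $(0,3,3,0)$ has eigenvalues $18,0,-18$. A local center-unstable manifold is a graph over $(\lambda_1,q)$, and contains the invariant curve $(0,3,3,q)$. On it, $\dot q=q(9q/(1-q)+O(\lambda_1))$. So its orbits with small $\lambda_1,q\geq0$ tend backwards to the fixed point. Choose an arc in this quadrant joining the two axes.

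Along the resulting forward orbits, $\max\lambda_i$ cannot increase, $\min\lambda_i$ cannot decrease, and $\lambda_2\geq2$ is preserved. In particular, $\dot q>0$ when $q>3/4$. The orbits which cross $q=4/5$ form an open set containing the end $\lambda_1=0$ of the arc. Those which tend to the sink $(2,2,2,0)$ form a disjoint open set containing the other end. Take an orbit in neither set. It has $\lambda_i\to2$ exponentially, and hence $q\to1/2$.

The point $(2,2,2,\frac12)$ is the complex-hyperbolic cusp. Linearizing there gives $\lambda_1-\lambda_3=O(e^{-4t})$, while $\lambda_2-2$ and $q-\frac12$ are $O(e^{-6t})$. This proves (i), apart from the sign of $c_*$.

At the other end, put $dt=a\,ds$. We may scale $x$ so that $a\mathsf X\to1$. Then $\lambda_1=e^{(2+o(1))s}$, and
$$\frac{d\log(bc)}{ds}=O(\lambda_1),\quad\frac{d\log(ab)}{ds}=1+O(\lambda_1),\quad\frac{d(c/b)}{ds}=-1+O(\lambda_1)\frac cb .$$
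Scale $z$ so that $bc\to1$. Integration gives (ii), with $r$ a multiple of $e^s$. Finally, $abc(a'/a-c'/c)$ is constant by the Einstein equations, and equals $1$ by (ii). Hence $c_*>0$.
\end{proof}

Shift $t$ so that $t=0$ at a small fixed value of $r$. Let $\epsilon\asymp p^{-7}$, and divide the $(x,z)$-plane by a lattice with basis $(2\pi,0)$, $(x_0,\epsilon)$. Regard $\theta$ as a connection on a circle bundle with period $2\pi\epsilon$ and generator $\xi$.

On $\RR^3$, with cylindrical coordinates $(r,x,z)$, let $V_\epsilon$ be the periodic harmonic function whose average in $z$ is $\log(r_0/r)$, and which has a pole $\epsilon/(2d)$ at each point $r=0$, $z\in\epsilon\ZZ$. Here $d$ is the distance to the nearest pole. Using $V_\epsilon$ in \eqref{gh}, with $d\theta=*dV_\epsilon$ for the appropriate orientation, gives a smooth Gibbons-Hawking metric with flat $\Lambda^-$ \cite{ov,gw}. It approaches \eqref{gh} exponentially in $r/\epsilon$.

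Divide this metric by the screw motion $(x_0,\epsilon)$, and splice it to $g_*$ at $r\asymp\epsilon^{1/2}$. The result is a metric $g_\Phi$ on the interior of $\Phi$. We call the fixed point the {\em nut}.

Call a tensor on $\Phi$ {\em balanced} if its lift to the infinite cyclic cover is invariant under $\xi$, under the lifted rotation in $x$, and under the half-turn $(x,z)\mapsto(-x,-z)$ preserving $\theta$. We make $g_\Phi$ balanced. Averaging defines the balanced part of any tensor, both on $\Phi$ and on the cusp $g_\infty$.

Let $\rho=r+\epsilon$ for $t\le0$, extended so that $\rho=1$ for $t\geq1$. Up to powers of $\log p$, the local covers have bounded geometry at scale $\rho$, and balls of radius $\rho$ in $\{t\le1\}$ have volume $\rho^2\epsilon^2$. Set
$$\|h\|_m=\sum_{i\le m}\|\rho^{i-1}\nabla^ih\| .$$
Let $\eta=(d\xi^\flat)^+$, which has size $\rho^{-1}$ up to logarithms. A self-dual form satisfies the {\em nut condition} if it is $L^2$-orthogonal to $\chi\eta$ at each nut. Here $\chi$ is a standard radial bump function of radius $d_0=\epsilon/|\log\epsilon|$.

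\begin{lem}\label{hardy}
For the Gibbons-Hawking metric, let $\phi$ be a self-dual $2$-form compactly supported in $r\le p^{-\delta}$ and satisfying the nut condition. Then
$$\|\phi\|_1\le Cp^{\delta/2}\|d\phi\|.$$
This also holds for forms with values in $\Lambda^-$. For functions it holds with no condition.
\end{lem}

\begin{proof}
By cutting off over many periods, it suffices to treat compactly supported forms on the cyclic cover, where $\Lambda^-$ has a parallel frame. Put $\varpi=(r+\epsilon)^{\delta/20}$. Hardy's inequality on $\RR^3$ gives $\|\varpi f/d\|\le C\|\varpi\nabla f\|$, which settles the case of functions. For forms, it suffices to bound $\|\phi/\rho\|$, since the Weitzenb\"ock formula then bounds $\nabla\phi$.

The exact form $d\iota_\xi\phi=\Lie_\xi\phi-\iota_\xi d\phi$ has self-dual and anti-self-dual parts of equal norm. So $\|\Lie_\xi\phi\|\le2\|d\phi\|$. The part of $\phi$ with zero circle average therefore has norm at most $2\epsilon\|d\phi\|$.

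We may now assume that $\phi=\alpha\wedge\theta-V{*\alpha}$, for a $1$-form $\alpha$ on $\RR^3$, with $V=V_\epsilon$. The densities of $|\phi|^2$ and $|d\phi|^2$ on $\RR^3$ are proportional to
$$V|\alpha|^2\qquad\text{and}\qquad|d\alpha|^2+\big(\dv\alpha+2\langle d\log V,\alpha\rangle\big)^2 .$$
Since $\varpi^2$ is uniformly an $A_2$ weight, the weighted Calder\'on-Zygmund inequality \cite[Ch.~V]{stein} gives
$$\|\varpi\alpha/d\|\le C\|\varpi\nabla\alpha\|\le C\big(\|\varpi\,d\alpha\|+\|\varpi\dv\alpha\|\big).$$
For $d\geq Rd_0$ we have $d\,|d\log V|\le C(1/R+1/\log p)$. So this term can be absorbed if $R$ is large and fixed. After cutting off, we obtain the weighted estimate, with an error term given by the norm of $\phi$ on the balls $d\le2Rd_0$.

Rescaled about a nut, the metric converges to Taub-NUT, with $V=1+1/(2d)$. If the error term could not be absorbed, compactness would give a non-zero closed invariant self-dual form on Taub-NUT, satisfying the nut condition, with $\phi/(1+d)\in L^2$. Then $\alpha=df$, and $Vf$ is harmonic, with at most a simple pole and with sublinear growth. Hence $f$ is an affine function of $1/V$, and $\phi$ is a multiple of $d(\theta/V)=\eta$. This contradicts the nut condition.

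Removing $\varpi$ and the powers of $V$ costs at most $p^{\delta/2}$.
\end{proof}

The lemma persists for metrics within $p^{-3\delta/4}$ of the Gibbons-Hawking metric in scale-invariant $C^2$ norm. This includes $g_\Phi$.

\begin{lem}\label{bal}
Balanced, compactly supported symmetric $2$-tensors on $(\Phi,g_\Phi)$ satisfy
$$\|h\|_1^2\lesssim\langle Lh,h\rangle,\qquad\int_{t\geq0}|h|^2\le C\langle Lh,h\rangle .$$
For a balanced vector field $Y$, there is a constant $e$ such that $Y'=Y-e\xi$ satisfies
$$\|\rho^{-1}Y'\|_{1,\{t\le0\}}\lesssim\|\nabla^*\nabla Y-\Ric Y\|_{\{t\le1\}}+\|Y\|_{H^1(t\le1)} .$$
\end{lem}

\begin{proof}
The pairing of $h$ with $\chi\eta$ is a vector in $\Lambda^-\cong\RR^3$ fixed by the rotations and the half-turn. It therefore vanishes, and Lemma \ref{hardy} applies near the nut. On $r\geq p^{-\delta}/2$ we have $R^-\le-c\rho^3$. The splicing changes \eqref{chiral} by at most $p^{-3}\|h\|_1^2$. This gives both inequalities for the trace-free part. The trace is handled by the scalar Hardy inequality.

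For $Y$, cut off at $r\asymp p^{-\delta}$ and pass to the Gibbons-Hawking metric, with its parallel complex structures $I_i$. The components of $\nabla Y$ are $\dv Y$, $d^-Y$, $d^+(I_iY)$ and $d^+Y$. The exterior derivative of each is bounded in $L^2$ by $C\|\nabla^*\nabla Y\|$. The first two are collections of functions. The $d^+(I_iY)$ make up the trace-free part of the balanced tensor $\Lie_Yg$. The last satisfies the nut condition after we subtract a cut-off multiple $e\xi$, with $|e|\epsilon\lesssim\|\nabla Y\|$.

Lemma \ref{hardy} thus bounds $\|\rho^{-1}\nabla Y'\|$. The torus fixes no tangent vector at the nut, so the Poincar\'e inequality bounds $\rho^{-2}Y'$ on $r\le\epsilon$. The radial Hardy inequality extends this bound outwards.
\end{proof}

Unbalanced tensors can move the nut, and are much less strongly controlled. We can estimate them once the metric is almost exactly Einstein.

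\begin{lem}\label{core}
Let $g$ be a balanced metric on a region $\{t\le t_1\}\subset\Phi$, with $t_1\geq2$. Suppose that $\rho^i|\nabla^i(g-g_\Phi)|\lesssim p^{-2}$ for all $i$, and that $\Ric_g+6g=O(p^{-100})$ in $C^3$. Then all symmetric $2$-tensors compactly supported in this region satisfy
$$\|h\|^2\le p\,\langle L_gh,h\rangle,\qquad\int_{t\geq0}|h|^2\le C\langle L_gh,h\rangle .$$
\end{lem}

\begin{proof}
We omit the terms involving $\Ric_g+6g$, which are too small to matter, and take $h$ trace-free. Let $r_1=p^{-1/3}$ and $r_2=p^{-1/20}$. On $r\geq r_1$, the curvature is within $p^{-2}\rho^{-2}$ of that of $g_*$, in the sense of $\lesssim$. So $R^-\le-c\rho^3$ there.

On $r\le r_1$, the scalar Hardy inequality and local estimates show that every tensor $\Psi$ satisfies
\begin{equation}\label{green}
\sup|\Psi|-\sup_{r=r_1}|\Psi|\lesssim\sup\rho^2|\nabla^*\nabla\Psi| .
\end{equation}
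By the Bianchi identity, $\nabla^*\nabla R^-$ is quadratic in $R^-$. Since $\rho^2|R^-|\lesssim r_1^2$, we deduce from \eqref{green} that $|R^-|\le C$.

For a Killing field $\xi'$, the derivative of $(d\xi'^\flat)^-$ is a multiple of $\iota_{\xi'}R^-$. The form $(d\xi^\flat)^-$ vanishes at the nut, and so has size $\lesssim\rho$. Let $\xi'$ be the lifted rotation, which the deck transformation changes by $\pm\epsilon\xi$. With the matching sign,
$$\omega=(d\xi'^\flat)^-\mp z\,(d\xi^\flat)^-$$
descends to $\Phi$, and satisfies $|\nabla\omega|\lesssim\rho$ and $|\nabla^*\nabla\omega|\lesssim1$. Normalize it to have unit length at the nut. At $r=r_1$ it approximates the $\lambda_1$-eigenform of $g_*$, with error $\lesssim r_1$. So \eqref{green} gives
$$|R^-+3(I-\omega\otimes\omega)|\lesssim r_1\qquad\text{on }r\le r_1 .$$
Patch $\omega$ to that eigenform to get a unit section on $r\le2r_2$, with $|\nabla\omega|\lesssim1$. Write $h=\phi\otimes\omega+h^\perp$ there. By \eqref{chiral},
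\begin{equation}\label{most}
\|d^\nabla h\|^2+\int_{r\le2r_2}|h^\perp|^2+\int_{r\geq r_2}\rho^3|h|^2\le C\langle L_gh,h\rangle+p^{-1/4}\|h\|^2 .
\end{equation}

We claim that $\|\phi'\|\lesssim r_2\|d\phi'\|$ for every self-dual $\phi'$ supported in $r\le2r_2$. Let $\eta'$ be $\eta$, computed with $g$ and cut off at $r\asymp p^{-\delta}$. Since $|d\eta|\le C|\xi|$, we have $\|d\eta'\|\lesssim\epsilon$. Choose $e$ so that $\phi'-e\eta'$ satisfies the nut condition. Then
$$\|\rho^{-1}(\phi'-e\eta')\|\lesssim\|d\phi'\|+|e|\epsilon .$$
The annulus $3r_2\le r\le4r_2$ contributes $|e|\epsilon/r_2$ to the left side, up to logarithms. So $|e|\epsilon\lesssim r_2\|d\phi'\|$, and the claim follows.

Apply the claim to a cut-off of $\phi$. It shows that $\|h\|^2$ is $\lesssim r_2^{-3}$ times the left side of \eqref{most}. As $r_2^{-3}p^{-1/4}=p^{-1/10}$, the last term of \eqref{most} can be absorbed.
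\end{proof}

\section{Almost-Einstein Metrics}

We now define a metric $g_0$ on $M$. First change $g_U$ negligibly, keeping it K\"ahler, so that it is torus-invariant near the centers of the triangles and exactly complex hyperbolic on $\nu\geq Tp^\delta$.

Perform the twist at the center of one triangle. To do so, replace the flat connection on the torus bundle by one whose curvature is a fixed bump form with the required integral. The fibers have size $T^{-1}$, so the resulting error is $O(T^{-1})$, on a set of volume $O(T^{-2})$.

In the $j$-th cusp, choose the lattice of the preceding section so that $g_\infty$ is isometric to this cusp, with $(2\pi,0)$ corresponding to $x_j$. This forces
\begin{equation}\label{eps}
\epsilon_j=c\,T/|x_j|^2\asymp p^{-7},\qquad e^{-2t}\asymp\epsilon_j\nu,
\end{equation}
with $c$ independent of $j$. Let $\nu_0=Tp^{2\delta}$, and splice $g_\Phi$ to the cusp on $\nu_0\le\nu\le2\nu_0$. Extend $\rho$ by $1$ to the rest of $M$.

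Let $\mathcal G(h)$ be the $L^2(g_0)$-gradient of $h\mapsto-\int(s+12)\,d\mu$, evaluated at the metric $g_0e^h$. Let $\mathcal H_h$ be its derivative. Write $\hat u=u-\frac12(\tr u)g_0$, and let $\mathcal Bu=-\dv\hat u$ be the Bianchi operator. Then
\begin{equation}\label{lin}
\mathcal H_0u=\tfrac12\widehat{Lu}-\mathcal B^*\mathcal Bu+\mathcal G(0)*u,\qquad\mathcal B\Lie_Yg_0=\nabla^*\nabla Y-\Ric Y .
\end{equation}
The small eigenvalues of the necks call for the norms
\begin{align*}
N_m(h)&=\inf\{T^{-1}|\mathbf c|+\|w\|_m:\ h=k_{\mathbf c}+w\},\\
N_m^*(f)&=\|\rho^2f\|_m+T\sup_{|\mathbf c|=1}|\langle f,k_{\mathbf c}\rangle| .
\end{align*}
We omit $m$ from estimates that hold for every $m$. Note that $|\langle f,h\rangle|\le N_0^*(f)N_0(h)$, and that $\rho^i|\nabla^iw|\lesssim p^7\|w\|_{i+3}$.

The twist contributes $T^{-2}$ to $N^*(\mathcal G(0))$. The splicing at $\nu_0$ contributes $(\epsilon_j\nu_0)^2\nu_0^{-1}$, and the region $r\lesssim\epsilon_j^{1/2}$ contributes $\epsilon_j^{3/2}$. Thus
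\begin{equation}\label{err}
N^*(\mathcal G(0))\lesssim p^{-9},\qquad\rho^2|\mathcal G(0)|\lesssim p^{-3}.
\end{equation}

\begin{lem}\label{nonlin}
If $N(h)\lesssim p^{-9}$, then $\rho^i|\nabla^ih|\lesssim p^{-2}$, and
\begin{align*}
N_m^*((\mathcal H_h-\mathcal H_0)u)&\lesssim p^{-3/2}N_{m+2}(u),\\
|\langle(\mathcal H_h-\mathcal H_0)u,u'\rangle|&\lesssim p^{-3/2}N_1(u)N_1(u').
\end{align*}
\end{lem}

\begin{proof}
Decompose $h$, $u$ and $u'$ as in the definition of $N$. A component $k_{\mathbf c}$ with $T^{-1}|\mathbf c|=1$ is $O(T)$ in $C^m$ and $O(T^{1/2})$ in $H^m$. Moreover, $\db k_{\mathbf c}=O(1)$ in $H^m$. A trilinear term containing three $w$-components is bounded by $p^7$ times the product of the norms. One containing one or two $w$-components is bounded by $T^{3/2}\asymp p^{15/2}$ times that product. This is what is required, and the weighted $L^2$ part of $N_m^*$ is estimated in the same way.

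There remains the case where all the tensors are $k$-components. For anti-Hermitian $k$, the metric $g_0e^k$ is almost-K\"ahler, with unchanged symplectic form $\omega$. By Blair's formula \cite{blair}, $\int(s+\frac12|\nabla\omega|^2)\,d\mu$ is independent of $k$, and $\nabla\omega$ is a multiple of the Nijenhuis tensor. So, up to constants, our functional is $\int|\db k+Q(k,\nabla k)|^2$, where $Q$ is at least quadratic. Every cubic term therefore contains a factor $\db k$, and again costs at most $T^{3/2}$. The higher terms contribute at most $T^3p^{-18}\asymp p^{-3}$.
\end{proof}

The tensor $\kappa$ gives an obstruction, which we absorb by a source in the first cusp. Identify constant horizontal trace-free tensors with numbers $\ell\in\CC$, so that $e_x^2-e_z^2$ in the $j$-th cusp corresponds to $x_j^2/|x_j|^2$. Let $S_\ell$ be the tensor $\ell$, multiplied by a bump function of $t$ supported in $\nu_0/2\le\nu\le\nu_0$.

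Suppose that $g=g_0e^h$ is balanced there, with $N(h)\lesssim p^{-9}$, and let $\bar g$ be its Heisenberg average. Define
$$\mathcal S_{\ell,g}(\dot g)=\int\langle S_\ell+\psi(t)\theta^2,\dot g\rangle_{g_0}\,d\mu_{g_0},$$
where $\psi$ is chosen so that the integrand vanishes for $\dot g=\partial_t\bar g$. Thus $\psi=0$ when $h=0$. This functional annihilates every $\Lie_Yg$, up to negligible terms. Indeed, averaging reduces this to $Y=f_1(t)\partial_t+f_2(t)\xi$, where it holds by the choice of $\psi$. Define the error $f=f(h,\ell)$ by
$$\langle f,u\rangle=\langle\mathcal G(h),u\rangle-\mathcal S_{\ell,g}\Big(\tfrac{d}{ds}\big|_{s=0}\,g_0e^{h+su}\Big).$$

We want corrections that stay balanced in the fillings. To get them, we send their unbalanced parts down the original cusps. A {\em mixed tensor} consists of
\begin{itemize}
\item a tensor on the part of $M$ lying outside $\{\nu>\nu_0\}$;
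\item an extension of its balanced part, from the collars $Tp^\delta\le\nu\le\nu_0$, to a balanced tensor on the fillings; and
\item an extension of the remaining part to the unfilled cusps, with zero balanced part.
\end{itemize}
The natural operators of $g_0$ act on mixed tensors. Integrals are summed over the pieces, and integration by parts remains valid.

\begin{lem}\label{coer}
Mixed symmetric $2$-tensors $u$ orthogonal to all the $S_\ell$ satisfy $N_1(u)^2\lesssim\langle Lu,u\rangle$.
\end{lem}

\begin{proof}
First let $u$ be a tensor on $U$, decomposed as in Proposition \ref{gap}(iii). The support of $S_\ell$ has volume $\asymp\nu_0^{-2}$, so orthogonality gives $|c_0|\le C\nu_0\|w\|$. This proves the inequality on $U$. It also gives
$$\|u\|^2_{H^1(\nu\geq\nu_0)}\le C\langle Lu,u\rangle,$$
with a uniform constant.

The twist does not affect these estimates. Near it, the part of $u$ with zero torus average has Rayleigh quotient at least $cT^2$, and can be split off by \eqref{ims}. On the invariant part, the quadratic form changes by $O(T^{-1})N_1(u)^2$.

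Finally, apply \eqref{ims} to the balanced part across $2\nu_0\le\nu\le p^6$. This region has length $\asymp\log p$, and on it $g_0$ is within $O(p^{-2})$ of the cusp metric. The outer piece is covered by the estimates above, and the inner piece by Lemma \ref{bal}. Both control the mass in this region with uniform constants, so the $o(1)$ errors are absorbed.
\end{proof}

\begin{prop}\label{iter}
For each $K$ and all large $p$, there are $h$ and $\ell$, continuous in $\zeta$, such that $g_0e^h$ is balanced on $\nu\geq\nu_0/2$ and
$$N(h)\lesssim p^{-9},\qquad|\ell|\lesssim p^{-4},\qquad N^*(f(h,\ell))=O(p^{-K}).$$
\end{prop}

\begin{proof}
Start with $h=0$ and $\ell=0$, using \eqref{err}. Suppose that $h$ is balanced on $\nu\geq CTp^\delta$, and that $N^*(f)=O(F)$, where $p^{-K}\le F\lesssim p^{-9}$. We will replace $F$ by $F/p$, at the cost of increasing $C$. Finitely many such steps prove the proposition.

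By Lemma \ref{coer} and elliptic regularity, there are a mixed tensor $u$ and a number $\ell'$ with
\begin{equation}\label{step}
\tfrac12\widehat{Lu}=-f+S_{\ell'},\qquad N(u)\lesssim F,\qquad|\ell'|\lesssim TF .
\end{equation}

We first show that $\mathcal Bu$ is small. The operator $\nabla^*\nabla-\Ric$ is coercive, so we can solve $\mathcal B\Lie_Yg_0=\mathcal Bu$ for a mixed vector field $Y$. Pair \eqref{step} with $\Lie_Yg_0$, and use \eqref{lin}. By diffeomorphism invariance, $f$ annihilates the variation of $h$ induced by $Y$, up to negligible terms. That variation differs from $\Lie_Yg_0$ by $O(|h||\nabla Y|+|\nabla h||Y|)$. Similarly, $\langle S_{\ell'},\Lie_Yg_0\rangle=0$, and
$$|\langle\mathcal H_0u,\Lie_Yg_0\rangle|\le C\int|\mathcal G(0)|\,(|u||\nabla Y|+|\nabla u||Y|).$$
On $\{t\le0\}$ we may replace $Y$ by $Y-e\xi$ in these bounds, since $\xi$ preserves $g_0$, $h$ and $u$. The second part of Lemma \ref{bal} then gives $\|\mathcal Bu\|^2\lesssim p^{-2}F\|\mathcal Bu\|$. Interpolation with \eqref{step} gives the same bound for the scaled derivatives of $\mathcal Bu$. Since $\|\mathcal Bk_j\|\le C/T$, we conclude that
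$$N^*(\mathcal H_0u+f-S_{\ell'})\lesssim p^{-2}F .$$

We next turn $u$ into an ordinary tensor. Take a collar $\nu\asymp Tp^\delta$ on which $f$ is balanced, and let $u'$ be the unbalanced part of $u$ there. Then $\mathcal H_0u'\lesssim p^{-2}F$ in every $H^m$. By the averaging principle, $u'$ is Heisenberg-invariant up to negligible terms. It is odd under the half-turn, so
$$u'=dt\odot\alpha_1(t)+\theta\odot\alpha_2(t)$$
for horizontal $1$-forms $\alpha_1,\alpha_2$.

Since $d\theta$ is non-degenerate, there is a unique invariant horizontal field $W(t)$ such that $u'-\Lie_Wg_0=dt\odot\alpha(t)$. By the Codazzi equation, the $dt$-horizontal component of $\mathcal H_0(dt\odot\alpha)$ is a non-zero constant multiple of $\alpha$. Hence $\alpha\lesssim p^{-2}F$ in every $H^m$. Subtract $\Lie_{\chi W}g_0$ from $u$, where $\chi$ rises from $0$ to $1$ as we go inwards, and then cut off the small remainder further in. The result $\tilde u$ is an ordinary tensor on $M$, balanced beyond the collar, and it satisfies the same estimates as $u$.

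Replace $(h,\ell)$ by $(h+\tilde u,\ell+\ell')$. By Lemma \ref{nonlin}, the new error is $\lesssim p^{-3/2}F$. For small $\delta$, this is $O(F/p)$.
\end{proof}

\section{Proofs of the Main Results}

Theorems \ref{A} and \ref{B} both follow from the next statement.

\begin{thm}\label{final}
For every sufficiently large $p$, the manifold $M$ determined by \eqref{data} carries an Einstein metric with $\lambda=-6$ and diameter at least $c\log p$.
\end{thm}

\begin{proof}
Take $g=g_0e^h$ and $\ell=\ell(\zeta)$ from Proposition \ref{iter}, with $K$ large and fixed.

{\em An exact solution with a source.} We claim that ordinary symmetric $2$-tensors orthogonal to the sources $S_{\ell'}$, $\ell'\in\CC$, satisfy
\begin{equation}\label{poly}
\|u\|^2\le p^6\langle L_gu,u\rangle .
\end{equation}
Localize across $2\nu_0\le\nu\le p^6$, as in Lemma \ref{coer}. Lemma \ref{core} applies to the inner piece. On the outer piece, the quadratic forms of $L_g$ and $L_{g_0}$ differ by $\lesssim p^{-3/2}N_1(u)^2$. This follows from \eqref{lin}, Lemma \ref{nonlin}, and the product estimate $\|(\mathcal B_g-\mathcal B_{g_0})u\|\lesssim p^{-3/2}N_1(u)$. The estimates in the proof of Lemma \ref{coer} therefore persist, and \eqref{poly} follows.

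The equation $f=0$ can be written as $\Ric_g+6g=\tilde S_\ell$. For fixed $g$, the tensor $\tilde S_\ell$ is real-linear in $\ell$, and differs from $S_\ell$ by $\lesssim p^{-2}|\ell|$ on the same support. Consider the equation
\begin{equation}\label{deturck}
\Ric_{g'}+6g'+\delta^*_{g'}\mathcal B_gu=\tilde S_{\ell'},\qquad g'=g+u,
\end{equation}
for $\ell'\in\CC$ and $u$ orthogonal to the sources, where $\delta^*$ is the symmetrized covariant derivative. Its linearization in $u$ is $\frac12L_g$, up to terms in $\Ric_g+6g$ that are absorbed by the estimates just given.

By \eqref{poly} and Schauder theory, the inverse of the linearization in $(u,\ell')$ is bounded by a power of $p$ independent of $K$. So are the quadratic terms. If $K$ is large, the contraction principle gives a smooth solution, continuous in $\zeta$, with
$$\|u\|_{C^2}+|\ell'-\ell|\le p^{-100}.$$

If $\ell'=0$, then $g'$ is Einstein. Indeed, \eqref{deturck} then shows that $\Ric_{g'}<0$, while the Bianchi identity gives $(\nabla^*\nabla-\Ric_{g'})\mathcal B_gu=0$. Hence $\mathcal B_gu=0$.

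{\em The obstruction.} Let $\mathsf a\in\CC$ have modulus one. Let $\tilde\kappa$ be the complex multiple of $\kappa$ whose horizontal trace-free part is $\mathsf a$. Transplant it to $M$, using its averages in the twisted region and in the cusps, and cut it off on $0\le t\le1$. Then $N(\tilde\kappa)\le C/T$.

The tensor $\mathcal H_0\tilde\kappa$ is $O(T^{-1})$ in the twisted region and $O(e^{-4t})$ in the fillings, and is negligible elsewhere. So $N^*(\mathcal H_0\tilde\kappa)\lesssim p^{-7}$. By Lemma \ref{nonlin},
$$|\langle\mathcal G(h)-\mathcal G(0),\tilde\kappa\rangle|\lesssim p^{-9}p^{-7}+p^{-3/2}p^{-9}p^{-5}=o(p^{-15}).$$

The twist contributes $O(T^{-3})=O(p^{-15})$ to $\langle\mathcal G(0),\tilde\kappa\rangle$. The rest comes from the three splicing collars at $\nu_0$. There, by Proposition \ref{ode},
$$g_0=g_\infty+\psi(t)(e_x^2-e_z^2)+O(e^{-6t}),$$
where $\psi=-c_*e^{-4t}$ on the inner side and $\psi=0$ on the outer side. Hence
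$$\mathcal G(0)=-\tfrac12(\psi''+4\psi')(e_x^2-e_z^2)+O(e^{-6t}).$$
The volume element is a universal multiple of $\epsilon_j^2e^{4t}dt$. Using Proposition \ref{gap}(ii), we integrate $(e^{4t}\psi')'$ across the collars. The result is a universal non-zero multiple of the real inner product of $\mathsf a$ with
$$\sum_j\epsilon_j^2\frac{x_j^2}{|x_j|^2},$$
up to an error $o(p^{-14})$.

On the other hand, the source term pairs with $\tilde\kappa$ to give $\mathsf v(\langle\ell,\mathsf a\rangle+o(|\ell|))$, where $\mathsf v\asymp\nu_0^{-2}$ is positive. Since $f=O(p^{-K})$, equations \eqref{data} and \eqref{eps} yield
$$p^{14}\,\mathsf v\,\ell'(\zeta)=c'(\im\zeta)^2\Big(1+\frac{2\zeta^2}{|\zeta|^6}\Big)+o(1),\qquad c'\neq0,$$
uniformly on the parameter disk.

The leading term has a non-degenerate zero at the center $\zeta=2^{1/4}i$, and no other zero in the disk. For large $p$, the continuous function $\ell'$ therefore has non-zero winding number around the boundary, and must vanish somewhere. At that value of $\zeta$, the metric $g'$ is Einstein. It is $o(1)$-close to $g_0$ in $C^0$, and $g_0$ has diameter at least $c\log p$.
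\end{proof}

By Proposition \ref{diffeo}, each of these manifolds is diffeomorphic to $\CP_2\#\CP_2$, which proves Theorem \ref{A}. The metrics have the same Einstein constant and unbounded diameters, so infinitely many of them are mutually non-homothetic. This proves Theorem \ref{B}.

\medskip

Since $\lambda<0$, Bochner's theorem shows that these metrics have no Killing fields, in keeping with the Li-Sun inequality. Our argument does not decide whether $\CP_2\#\CP_2$ also has an Einstein metric with $\lambda>0$. Nor does it decide whether the standard $3\CP_2$, the last definite connected sum allowed by the Hitchin-Thorpe inequality, is Einstein.

\begin{thebibliography}{99}
\bibitem{and} M.~Anderson, Dehn filling and Einstein metrics in higher dimensions, J. Differential Geom. 73 (2006).
\bibitem{art} D.~Artacho, Stability of Einstein 4-manifolds satisfying a chiral curvature condition, arXiv:2609.15159.
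\bibitem{bam} R.~Bamler, Construction of Einstein metrics by generalized Dehn filling, J. Eur. Math. Soc. 14 (2012).
\bibitem{bes} A.~Besse, {\em Einstein Manifolds}, Springer, 1987.
\bibitem{blair} D.~Blair, {\em Riemannian Geometry of Contact and Symplectic Manifolds}, 2nd ed., Birkh\"auser, 2010, Chapter 10.
\bibitem{cy1} S.-Y.~Cheng and S.-T.~Yau, On the existence of a complete K\"ahler metric on non-compact complex manifolds and the regularity of Fefferman's equation, Comm. Pure Appl. Math. 33 (1980).
\bibitem{cy2} S.-Y.~Cheng and S.-T.~Yau, The real Monge-Amp\`ere equation and affine flat structures, Proc. 1980 Beijing Symposium, Science Press, 1982.
\bibitem{dg} L.~Di Cerbo and M.~Golla, On the impossibility of four-dimensional complex-hyperbolic Einstein Dehn filling, Proc. Amer. Math. Soc. 151 (2023).
\bibitem{fks} J.~Fine, K.~Krasnov and M.~Singer, Local rigidity of Einstein 4-manifolds satisfying a chiral curvature condition, arXiv:1910.09790.
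\bibitem{fhj} X.~Fu, H.-J.~Hein and X.~Jiang, Asymptotics of K\"ahler-Einstein metrics on complex hyperbolic cusps, arXiv:2108.13390.
\bibitem{gw} M.~Gross and P.~Wilson, Large complex structure limits of K3 surfaces, J. Differential Geom. 55 (2000).
\bibitem{gl} M.~Gursky and C.~LeBrun, On Einstein manifolds of non-negative sectional curvature, Ann. Global Anal. Geom. 17 (1999).
\bibitem{hir} F.~Hirzebruch, Chern numbers of algebraic surfaces: an example, Math. Ann. 266 (1984).
\bibitem{hit} N.~Hitchin, Compact four-dimensional Einstein manifolds, J. Differential Geom. 9 (1974).
\bibitem{survey} C.~LeBrun, An overview of Einstein 4-manifolds, arXiv:2609.03033.
\bibitem{ll} C.~LeBrun and M.~Li, Einstein constants and smooth topology, revisited, arXiv:2611.24817.
\bibitem{ls} M.~Li and S.~Sun, Compact toric Einstein four-manifolds, arXiv:2610.10425.
\bibitem{lut} K.~Luttinger, Lagrangian tori in $\RR^4$, J. Differential Geom. 42 (1995).
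\bibitem{ov} H.~Ooguri and C.~Vafa, Summing up Dirichlet instantons, Phys. Rev. Lett. 77 (1996).
\bibitem{oz} T.~Ozuch, Positive Einstein metrics on infinitely many four-manifolds, arXiv:2610.08052.
\bibitem{page} D.~Page, A compact rotating gravitational instanton, Phys. Lett. B 79 (1978).
\bibitem{stein} E.~Stein, {\em Harmonic Analysis}, Princeton University Press, 1993.
\bibitem{zh} Y.~Zhang, Collapsing of negative K\"ahler-Einstein metrics, arXiv:1505.04728.
\end{thebibliography}
\end{document}
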